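\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\f{{\bf f}}\def\g{{\bf g}}\def\bk{\boldsymbol{k}}
\def\fa{\mathfrak{a}}\def\fd{\mathfrak{d}}\def\fl{\mathfrak{l}}
\def\fm{\mathfrak{m}}\def\fn{\mathfrak{n}}\def\fq{\mathfrak{q}}
\def\fz{\mathfrak{z}}\def\fB{\mathfrak{B}}\def\fC{\mathfrak{C}}
\def\A{\mathbb{A}}\def\C{\mathbb{C}}\def\Q{\mathbb{Q}}\def\Z{\mathbb{Z}}
\def\FF{\mathbb{F}}\def\TT{\mathbb{T}}\def\Qp{\overline{\mathbb{Q}}_p}
\def\cA{\mathcal{A}}\def\cF{\mathcal{F}}\def\cM{\mathcal{M}}\def\cO{\mathcal{O}}
\def\GL{{\rm GL}}\def\PGL{{\rm PGL}}\def\SL{{\rm SL}}
\def\Hom{{\rm Hom}}\def\End{{\rm End}}\def\diag{{\rm diag}}
\def\hot{\widehat{\otimes}}\def\half{\tfrac12}

\begin{document}

\title[Determining Hilbert Modular Forms of All Weights]
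{Determining Hilbert Modular Forms of All Weights by Boundedly Many Central Values of Rankin-Selberg Convolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Hilbert modular forms, Rankin-Selberg convolution, toric periods, $p$-adic local Langlands correspondence}
\subjclass[2020]{Primary 11F41, 11F67; secondary 11F33, 22E50}

\begin{abstract}
Let $F$ be a totally real field of degree $n$. For any level, we show that there are $O(n)$ fixed cusp forms $\f_i$ such that the central values $L(\f_i\otimes\g,\frac12)$ determine $\g$ among all primitive Hilbert cusp forms of that level, of trivial character and of arbitrary even weight. The implied constant is absolute. These values never vanish simultaneously, and their ratios generate the Hecke field of $\g$ over a fixed cyclotomic field.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

How many central values of twisted $L$-functions does it take to identify a cusp form? Luo and Ramakrishnan \cite{LR} showed that a newform over $\Q$ is determined by the central values of its quadratic twists, and they used twisted $L$-values to generate its Hecke field (see also \cite{BBMM}). Li \cite{Li} extended the determination theorem to number fields. Twists by cusp forms were treated by Luo \cite{Luo} as the level of the twisting form grows, and by Ganguly, Hoffstein and Sengupta \cite{GHS} as its weight grows. Hamieh and Tanabe \cite{HT1,HT2} obtained both of these results for Hilbert modular forms.

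Each of these theorems uses infinitely many values. Effective versions, beginning with Munshi \cite{Mun}, use finitely many, but the number grows with the forms being compared. Very recently, Jin \cite{Jin} found six explicit quadratic twists which determine the eigenforms for $\SL_2(\Z)$ in all weights at once. His proof rests on the explicit structure of modular forms of level one modulo $2$. We know of no such result for general levels, or over any other field.

We show that a fixed finite set of twists suffices over every totally real field and at every level, and that its size does not even depend on the level. Throughout, the forms to be determined have trivial character.

\begin{theorem}\label{main1}
Let $F$ be a totally real field of degree $n$, and let $\fn\subset\cO_F$ be a nonzero ideal. There are a cyclotomic field $C$ and cuspidal automorphic representations $\f_1,\dots,\f_r$ with $r\leq 340n$, of $\GL_2(\A_F)$ if $n$ is even and of $\GL_4(\A_F)$ if $n$ is odd, with the following properties. Let $\g$ and $\g'$ be primitive Hilbert cusp forms of levels dividing $\fn$ and of any weights in $2\mathbb{N}^n$.
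\begin{enumerate}
\item[(a)] At least one of the values $L(\f_i\otimes\g,\frac12)$ is nonzero.
\item[(b)] If there is $c\in\C$ such that
$$L\left(\f_i\otimes\g,\half\right)=c\,L\left(\f_i\otimes\g',\half\right)\qquad(1\leq i\leq r),$$
then $\g=\g'$.
\item[(c)] The ratios of the nonzero values $L(\f_i\otimes\g,\frac12)$ generate over $C$ the compositum of $C$ and the Hecke field of $\g$.
\end{enumerate}
\end{theorem}

This follows from a more precise result, in which the level is unbounded as well. Let $\fd$ be a squarefree ideal, prime to $\fn$, whose number of prime factors has the parity of $n$. Let $p\geq5$ be a prime which splits completely in $F$ and is prime to $\fd\fn$. Denote by $\cF$ the set of primitive forms of all weights in $2\mathbb{N}^n$ and of all levels
$$\fd\fm\fa^2,\qquad \fm\mid\fn,\quad \fa\mid p^\infty.$$
In Section~\ref{sec:prelim} we fix a CM extension $K/F$ and a prime $\fl$ of degree one, and we define a finite nonempty set $\Xi_m$ of anticyclotomic characters of $K$ of conductor $\fl^m$. Each $\chi\in\Xi_m$ gives a dihedral Hilbert cusp form $\f_\chi$ of parallel weight one.

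\begin{theorem}\label{main2}
There is an infinite set $\cM$ of integers $m\geq2$ with the following property. Put $r=170n$, take any $m_1<\dots<m_r$ in $\cM$, and take any $\chi_i\in\Xi_{m_i}$. Then {\rm(a)}, {\rm(b)} and {\rm(c)} hold for all $\g,\g'\in\cF$, with $\f_i=\f_{\chi_i}$ and $C=\Q(\chi_r)$.
\end{theorem}

In particular, when $n$ is odd, twists on $\GL_2$ still suffice at every level which is exactly divisible by some prime. Unlike Jin's twists, ours are not explicit, since the construction of $\cM$ is ineffective. We have not tried to optimize the constant $170$.

Both theorems are deduced in Section~\ref{sec:proof} from two propositions. The first moments used in \cite{Luo,HT1} are of no help here, because the conductor of $\g$ is unbounded while the twists stay fixed. We use instead a noetherian argument, in the spirit of the Faltings-Serre method. Waldspurger's formula expresses each central value through finitely many values of a quaternionic form (Section~\ref{sec:RS}). Proposition~\ref{prop:interp} says that, as $\g$ runs through $\cF$, all these values are specializations of elements of a single noetherian ring of dimension $O(n)$. Proposition~\ref{prop:sep} says that all but finitely many $\chi$ separate any two given forms. Hence each well-chosen twist lowers the dimension of the set of pairs not yet separated, and this set is empty after $O(n)$ steps.

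The main difficulty is Proposition~\ref{prop:interp}. The forms in $\cF$ have unbounded weights and may be supercuspidal at $p$, so Hida and Coleman families do not cover them. We take $p$ inert in $K$ and prove that the coinvariants of completed homology under the resulting compact torus form a finite module over the centre of Pa\v{s}k\={u}nas's category \cite{Pas}. This is done in Section~\ref{sec:langlands}, and the dimension is bounded in Section~\ref{sec:interp}. The use of this centre to obtain finiteness statements for completed homology follows Pan \cite{Pan}. Proposition~\ref{prop:sep} is proved in Section~\ref{sec:sep} by adapting the non-vanishing method of Vatsal \cite{Vat} and Cornut-Vatsal \cite{CV1,CV2} to two forms. For that method in higher weight, see \cite{CH,Hung}.

\section{Notations and Preliminaries}\label{sec:prelim}

\subsection{The Base Field}
Let $F,\fd,\fn,p$ be as in Theorem~\ref{main2}. We fix a totally imaginary quadratic extension $K/F$ in which the primes dividing $\fd p$ are inert, the primes dividing $\fn$ split, and at least one finite prime ramifies. Its quadratic character is denoted by $\eta$. We also fix an odd prime $\ell$, prime to $\fd\fn p$, which splits completely in $K$, and a prime $\fl$ of $F$ above $\ell$. These exist by weak approximation and Chebotarev's theorem.

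We identify $\C$ with $\Qp$. For a compact space $Y$, we write $C(Y)$ for the space of continuous functions from $Y$ to finite extensions of $\Q_p$ inside $\Qp$.

\subsection{Hilbert Modular Forms}
A primitive form $\g$ of weight $\bk\in2\mathbb{N}^n$ corresponds to a cuspidal representation $\pi_\g$ of $\PGL_2(\A_F)$, whose conductor is the level of $\g$. The Hecke field $\Q(\g)$ is generated by the eigenvalues on $\pi_\g$ of the double coset operators ${\rm T}_\fq$ at the primes not dividing the level. The group ${\rm Aut}(\C)$ acts on primitive forms, preserving the level and permuting the entries of the weight, and $\Q(\g)$ is the fixed field of the stabilizer of $\g$ (see \cite[Section~2]{Shi}). In particular ${\rm Aut}(\C)$ preserves $\cF$.

\subsection{Quaternionic Forms}
Let $B$ be the totally definite quaternion algebra over $F$ of discriminant $\fd$. Embed $K$ in $B$, and choose a maximal order $\cO_B\supset\cO_K$. Consider the algebraic groups $G=B^\times/F^\times$ and $T=K^\times/F^\times$. We write $G_f,T_f$ for their points over the finite ad\`eles, $G_v,T_v$ for their points over $F_v$, and $G_p,T_p$ for the products over $v\mid p$. A superscript indicates omitted places. Thus $G_p\cong\PGL_2(\Q_p)^n$, and $T_p$ is compact. Groups act on functions by right translation.

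If $v$ splits in $K$, we identify $\cO_{B,v}$ with $M_2(\cO_{F_v})$ so that $K_v$ is diagonal, and $F_v^\times$ with $T_v$ by $y\mapsto\diag(y,1)$. For $\fm\mid\fn$, let $U(\fm)=\prod_{v\nmid p}U_v$, where $U_v$ is the image of $\cO_{B,v}^\times$ if $v\nmid\fm$, and of the usual subgroup of type $\Gamma_0(\fm)$ if $v\mid\fm$. Put
$$X_\fm=G(F)\backslash G_f/U(\fm),\qquad X=\coprod_{\fm\mid\fn}X_\fm.$$
The profinite set $X$ has finitely many orbits under any compact open subgroup of $G_p$. The operators ${\rm T}_\fq$ with $\fq\nmid\fd\fn p$ act on $C(X)$ and commute with $G_p$.

Let $\g\in\cF$ have weight $\bk$ and level $\fd\fm\fa^2$, and let $\pi=\otimes\pi_v$ be the Jacquet-Langlands transfer of $\pi_\g$ to $G$. For finite $v\nmid p$, the space $\pi_v^{U_v}$ is a line. For $v\mid p$, the conductor exponent of $\pi_v$ is even and $\eta_v$ is unramified, so
$$\epsilon(\pi_v)\epsilon(\pi_v\otimes\eta_v)=1=\eta_v(-1).$$
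By Tunnell's theorem \cite{Tun}, this is the condition for $\pi_v^{T_v}$ to be a line. Let $\Phi_v$ span the line just described.

Put $V_{\bk}=\bigotimes_j({\rm Sym}^{k_j-2}\otimes\det^{1-k_j/2})$. Up to scalars, it has a unique nonzero $T$-invariant linear form $\lambda$. The vector $\otimes\Phi_v$ is realized as a locally constant function $\Phi_\g:G_f\to V_{\bk}$ with $\Phi_\g(\gamma x)=\gamma\Phi_\g(x)$ for $\gamma\in G(F)$. We take $\Phi_\g$ and $\lambda$ to be defined over a number field, and set
$$\phi_\g(x)=\lambda\left(x_p^{-1}\Phi_\g(x)\right).$$
This is a nonzero element of $C(X_\fm)^{T_p}$. We regard it as a function on $G_f$, and also as a function on $X$ which vanishes outside $X_\fm$. If $x_p\in T_p$, then $\phi_\g(x)=\lambda(\Phi_\g(x))$. At such points, therefore, $\phi_\g$ takes values in a fixed number field, and it agrees with the complex automorphic form $\lambda(x_\infty^{-1}\Phi_\g(x))$ at $x_\infty=1$.

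A vector in a representation of $G_p$, or of one of its factors, is called locally algebraic if it lies in a finite-dimensional subspace on which some open subgroup acts through an algebraic representation.

\begin{lemma}\label{lem:mult}
The locally algebraic vectors in $C(X_\fm)^{T_p}$ on which the operators ${\rm T}_\fq$ act with the eigenvalues of $\g$ are exactly the multiples of $\phi_\g$.
\end{lemma}

\begin{proof}
The space of locally algebraic vectors in $C(X_\fm)$ is the direct sum of the spaces $(\pi'^{\,p}_f)^{U(\fm)}\otimes\pi'_p\otimes V_{\bk'}^\vee$, where $\pi'$ runs over the automorphic representations of $G$ and $\bk'$ is the weight of $\pi'$ \cite[Section~3.2]{Em1}. By strong multiplicity one, only $\pi'=\pi$ has the given eigenvalues. Open subgroups of $T_p$ are Zariski dense in the torus, so $(\pi_p\otimes V_{\bk}^\vee)^{T_p}=\pi_p^{T_p}\otimes\lambda$, which is a line.
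\end{proof}

\subsection{Anticyclotomic Characters}
Let $Cl_\infty$ be the quotient of $T(F)\backslash T_f$ by the image of $\prod_{v\neq\fl}\cO_{K_v}^\times$. The map from $\Z_\ell^\times\subset T_\fl$ to $Cl_\infty$ has finite kernel and cokernel. Hence the torsion subgroup $\Delta$ of $Cl_\infty$ is finite, the quotient $\Gamma=Cl_\infty/\Delta$ is isomorphic to $\Z_\ell$, and $1+\ell\Z_\ell$ injects into $\Gamma$.

For $m\geq2$ put $Cl_m=Cl_\infty/(1+\ell^m\Z_\ell)$, and let $\Xi_m$ be the set of faithful characters of the cyclic $\ell$-group $Cl_m/\Delta$. These are the characters of $\Gamma$ of conductor $\fl^m$. If $v$ is not split in $K$, then $T_v$ has finite image in $Cl_\infty$, so $\chi_v=1$ for all $\chi\in\Xi_m$.

\subsection{Distribution of CM Points}
Write $u(x)=\left[\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right]\in G_\fl$ and $\xi_m=u(\ell^{-m})$. We have
\begin{equation}\label{eqn:commute}
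\diag(y,1)\,\xi_m=\xi_m\,u\left((y-1)\ell^{-m}\right)\diag(y,1),
\end{equation}
so $t\mapsto\phi_\g(t\xi_m)$ is a function on $Cl_m$. Let $G_f^1\subset G_f$ be the image of the elements of reduced norm one. We need the following consequence of Ratner's theorems, due to Cornut and Vatsal.

\begin{proposition}\label{prop:CV}
Let $r_1,\dots,r_k\in T_f$ be pairwise distinct modulo $T(F)T_f^\fl$. Let $t_0\in T_f$, let $b_1,\dots,b_k\in G_f^1$, and let $U\subset G_f$ be a compact open subgroup. For every sufficiently large $m$ there is $t\in T_f$ such that
$$tr_i\xi_m\in G(F)\,t_0r_ib_i\,U\qquad(1\leq i\leq k).$$
\end{proposition}

This is \cite[Corollary~2.10]{CV1} for the definite algebra $B$, with $P=\fl$, $\mathfrak{S}=\{\emptyset\}$ and $\mathcal{G}={\rm Gal}(K^{\rm ab}/K)$. It is applied to the points $\xi_m$, which lie in one $\fl$-isogeny class, have unbounded conductor and have reduced norm one. Our hypothesis says that the $r_i$ are distinct modulo the $P$-rational elements of that paper.

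\section{Rankin-Selberg Convolution}\label{sec:RS}

For $\chi\in\Xi_m$, let $\f_\chi$ be the automorphic induction of $\chi$ to $F$. It is cuspidal because $\chi^2\neq1$. We use the unitary normalization
$$L(\f_\chi\otimes\g,s)=L(s,\pi_{\g,K}\otimes\chi),$$
where $\pi_{\g,K}$ is the base change to $K$ and the archimedean factors are omitted. Define the period
$$I_\chi(\g)=\sum_{t\in Cl_m}\chi(t)\phi_\g(t\xi_m).$$

\begin{lemma}\label{lem:wald}
For each $\g\in\cF$ there is $A_\g\in\C^\times$ such that, for all $m\geq2$ and $\chi\in\Xi_m$,
$$I_\chi(\g)I_{\chi^{-1}}(\g)=A_\g\,\ell^m\,L\left(\f_\chi\otimes\g,\half\right).$$
Moreover, for each finite $v$ there is a $T_v$-invariant linear form on $\pi_v$ which does not vanish at $\Phi_v$.
\end{lemma}

\begin{proof}
Fix nonzero invariant bilinear forms on the $\pi_v$. For a pure tensor $\varphi\in\pi$, Waldspurger's formula (\cite[Proposition~7]{Wal}, \cite[Theorem~1.4]{YZZ}) reads
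$$\int\varphi\chi\cdot\int\varphi\chi^{-1}=c\,L\left(\f_\chi\otimes\g,\half\right)\prod_v\frac{c_vJ_v(\chi_v)}{L(\frac12,\pi_{\g,K,v}\otimes\chi_v)},$$
where the integrals are over $T(F)\backslash T(\A_F)$ and
$$J_v(\chi_v)=\int_{T_v}(t\varphi_v,\varphi_v)\chi_v(t)\,dt.$$
The nonzero constants $c,c_v$ do not depend on $\varphi$ or $\chi$, and almost all the factors equal $1$. We apply this to the translate by $\xi_m$ of the complex form attached to $\Phi_\g$.

If $v$ is not split in $K$, the factor at $v$ does not depend on $\chi$, since $\chi_v=1$. It is nonzero provided that $\varphi_v$ has nonzero projection to $\pi_v^{T_v}$, a space of dimension at most one. If $v$ is archimedean or inert, then $\varphi_v$ is itself invariant. If $v$ is ramified, the projection is $\frac12(\Phi_v+\varpi\Phi_v)$ for a uniformizer $\varpi$ of $K_v$. Were this zero, the line through $\Phi_v$ would be stable under $U_v$ and $\varpi$, which generate $G_v\cong\PGL_2(F_v)$. This is impossible.

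If $v$ is split, let $W$ be the image of $\varphi_v$ in the Kirillov model for an additive character of conductor $\cO_{F_v}$. The invariant form is $\int W(y)W'(-y)\,d^\times y$, and $\chi_v(-1)=1$. Hence
$$J_v(\chi_v)=\int_{F_v^\times}W\chi_v\,d^\times y\cdot\int_{F_v^\times}W\chi_v^{-1}\,d^\times y.$$
For a normalized new vector and an unramified character, this is $L(\frac12,\pi_v\otimes\chi_v)L(\frac12,\pi_v\otimes\chi_v^{-1})$. So the factor at $v\neq\fl$ is nonzero and independent of $\chi$. At $v=\fl$ the local $L$-factor is $1$, and the two integrals are normalized Gauss sums of conductor $\ell^m$. Their product is a nonzero constant times $\ell^{-m}$.

The global integral is a constant times $|Cl_m|^{-1}I_\chi(\g)$, and $|Cl_m|$ is proportional to $\ell^m$. This gives the formula. For the last assertion, the same computations with the trivial character show that $\Phi\mapsto\int_{T_v}(t\Phi,\Phi_v)\,dt$ is nonzero at $\Phi_v$.
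\end{proof}

\begin{lemma}\label{lem:fe}
For each $\g\in\cF$ there are $w_\g=\pm1$ and $s_\g\in T_f$ such that, for all $m\geq2$ and $\chi\in\Xi_m$,
$$I_{\chi^{-1}}(\g)=w_\g\,\chi(s_\g)\,\chi_\fl(\ell)^{-2m}\,I_\chi(\g).$$
\end{lemma}

\begin{proof}
Let $j\in G(F)$ be an element of order two with $jtj=t^{-1}$ on $T$. Then $I_{\chi^{-1}}(\g)=\sum_t\chi(t)\phi_\g(tj\xi_m)$.

If $v\mid\fd p$, then $j_v$ acts by a sign on the line of $T_v$-invariants. If $v\mid\fm$, then $j_v$ is an element of $T_v$ times the Atkin-Lehner involution. At the other finite places $j_v\in T_vU_v$, because the maximal orders containing $\cO_{K_v}$ are conjugate under $K_v^\times$, and $j_v\in U_v$ for almost all $v$. Hence $j^\fl\phi_\g=w_\g t'\phi_\g$ for some $w_\g=\pm1$ and $t'\in T_f^\fl$.

Finally, $j_\fl=t''\left[\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right]$ with $t''\in T_\fl$, and
$$\begin{bmatrix}0&1\\1&0\end{bmatrix}u(x)=\begin{bmatrix}x^{-1}&0\\0&x\end{bmatrix}u(x)\begin{bmatrix}-1&0\\x^{-1}&1\end{bmatrix}.$$
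Thus $j_\fl\xi_m\in t''\diag(\ell^{2m},1)\xi_mU_\fl$, and we may take $s_\g=(t't'')^{-1}$.
\end{proof}

\section{Proof of Main Result}\label{sec:proof}

The next two propositions are proved in Sections~\ref{sec:langlands} through~\ref{sec:sep}.

\begin{proposition}\label{prop:interp}
There are a commutative algebra $\cA$, finite as a module over
$$\Z_p[[x_1,\dots,x_{3n}]][z_1,\dots,z_{81n}],$$
and for each $\g\in\cF$ a homomorphism $\omega_\g:\cA\to\Qp$ and a constant $\kappa_\g\in\Qp^\times$, with the following properties.
\begin{enumerate}
\item Each $\omega_\g$ maps $\Z_p[[x_1,\dots,x_{3n}]]$ continuously into a finite extension of $\Q_p$.
\item For every $y\in G_f$ there is $a_y\in\cA$ such that $\omega_\g(a_y)=\kappa_\g\phi_\g(y)$ for all $\g\in\cF$.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{prop:sep}
Let $\g,\g'\in\cF$ and $c\in\C$, and suppose that $\g\neq\g'$ or $c=0$. Then only finitely many $\chi\in\bigcup_m\Xi_m$ satisfy
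$$L\left(\f_\chi\otimes\g,\half\right)=c\,L\left(\f_\chi\otimes\g',\half\right).$$
\end{proposition}

The following lemma turns this pointwise finiteness into a uniform bound.

\begin{lemma}\label{lem:cut}
Let $\mathcal{R}$ be a noetherian ring of dimension at most $d$, and let $\Omega$ be a set of homomorphisms from $\mathcal{R}$ to a field. Let $(h_m)_{m\geq2}$ be elements of $\mathcal{R}$ such that each $\omega\in\Omega$ kills $h_m$ for only finitely many $m$. Then there is an infinite set $\cM$ such that each $\omega\in\Omega$ kills $h_m$ for at most $d$ values of $m\in\cM$.
\end{lemma}

\begin{proof}
For a finite set $S$ of indices, let $\Omega_S$ consist of the $\omega$ which kill $h_m$ for all $m\in S$. Put $J_S=\bigcap_{\omega\in\Omega_S}\ker\omega$, with $J_S=\mathcal{R}$ if $\Omega_S$ is empty. We give the zero ring dimension $-\infty$. It suffices to construct $m_1<m_2<\cdots$ such that $\dim\mathcal{R}/J_S\leq d-|S|$ for every finite subset $S$ of the sequence, since then $\Omega_S$ is empty when $|S|>d$.

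Suppose $m_1,\dots,m_k$ have been chosen. Let $S$ be a subset of them, and let $\mathfrak{p}$ be a prime minimal over $J_S$. Some $\omega\in\Omega_S$ kills $\mathfrak{p}$. Indeed, otherwise every $\ker\omega$ would contain one of the other minimal primes, and their intersection would lie in $J_S\subset\mathfrak{p}$.

Choose one such $\omega$ for each of the finitely many pairs $(S,\mathfrak{p})$, and take $m=m_{k+1}>m_k$ so that none of them kills $h_m$. Then $h_m$ lies in no minimal prime over any of these $J_S$. Since $J_{S\cup\{m\}}$ contains $J_S$ and $h_m$, we get $\dim\mathcal{R}/J_{S\cup\{m\}}\leq\dim\mathcal{R}/J_S-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
Take a second copy $x',z'$ of the variables in Proposition~\ref{prop:interp} and one more variable $w$, and put
$$\Lambda=\Z_p[[x,x']][z,z',w][1/p].$$
Extend scalars from each of two copies of $\cA$ to $\Lambda$, and let $\mathcal{R}$ be the tensor product of the results over $\Lambda$. It is finite over $\Lambda$, so it is noetherian of dimension at most $6n+162n+1=168n+1$. Write $a_y$ and $a'_y$ for the two images of $a_y$ in $\mathcal{R}$.

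A triple $(\g,\g',c)$ as in Proposition~\ref{prop:sep} defines a homomorphism $\omega:\mathcal{R}\to\Qp$. It is given by $\omega_\g$ and $\omega_{\g'}$ on the two copies of $\cA$, and by
$$\omega(w)=c\,\kappa_\g^2A_\g/(\kappa_{\g'}^2A_{\g'}).$$
Let $\Omega$ be the set of these homomorphisms. Choose representatives for $Cl_m$ in $T_f$, and put
$$h_m=\prod_{\chi\in\Xi_m}\ \sum_{s,t\in Cl_m}\chi(st^{-1})\left(a_{s\xi_m}a_{t\xi_m}-w\,a'_{s\xi_m}a'_{t\xi_m}\right).$$
As $\Xi_m$ is stable under Galois conjugation, this is a polynomial in $w$, the $a_y$ and the $a'_y$ with integer coefficients. So $h_m\in\mathcal{R}$. By Lemma~\ref{lem:wald},
$$\omega(h_m)=\prod_{\chi\in\Xi_m}\kappa_\g^2A_\g\ell^m\Big(L\left(\f_\chi\otimes\g,\half\right)-c\,L\left(\f_\chi\otimes\g',\half\right)\Big).$$
Proposition~\ref{prop:sep} allows us to apply Lemma~\ref{lem:cut}. Since $168n+1<170n$, we obtain (b), and we obtain (a) by taking $c=0$.

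Let $\sigma\in{\rm Aut}(\C)$ fix $\Q(\chi_r)$, which contains the values of every $\chi_i$. The conjugate of $\Phi_\g$ by $\sigma$ is a multiple of $\Phi_{\g^\sigma}$, and the conjugate of $\lambda$ is again $T$-invariant. So $\sigma(I_{\chi_i^{\pm1}}(\g))$ equals $I_{\chi_i^{\pm1}}(\g^\sigma)$ times a nonzero constant independent of $i$ and of the sign. By Lemma~\ref{lem:wald}, $\sigma$ sends the projective point $[L(\f_i\otimes\g,\frac12)]_i$ to $[L(\f_i\otimes\g^\sigma,\frac12)]_i$. By (b), it fixes this point if and only if $\g^\sigma=\g$. This proves (c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main1}]
Choose $p\geq5$ prime to $\fn$ and completely split in $F$. If $n$ is even, apply Theorem~\ref{main2} with $\fd=\cO_F$.

If $n$ is odd, choose a totally real quadratic extension $F'/F$ in which the primes dividing $p\fn$ split and some finite prime ramifies. Let $\eta'$ be its quadratic character. If $\g$ and $\g'$ have levels dividing $\fn$, then $\pi_\g\not\cong\pi_{\g'}\otimes\eta'$, as one sees at a ramified prime. So base change to $F'$ is injective on these forms and preserves cuspidality \cite[Chapter~3]{AC}. Its image consists of primitive forms of even weight and level dividing $\fn\cO_{F'}$. It commutes with ${\rm Aut}(\C)$, and therefore preserves their Hecke fields.

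Now apply Theorem~\ref{main2} over $F'$ with $\fd=\cO_{F'}$. Let $\f_i$, for $1\leq i\leq340n$, be the automorphic induction of $\f_{\chi_i}$ from $F'$ to $F$. It is cuspidal, because $\f_{\chi_i}$ is ramified at $\fl$ but not at its conjugate over $F$. Since $L(\f_i\otimes\g,s)=L(\f_{\chi_i}\otimes\g_{F'},s)$, the theorem follows.
\end{proof}

\section{Application of the $p$-adic Local Langlands Correspondence}\label{sec:langlands}

Put $H=\PGL_2(\Q_p)$ and $H_0=\PGL_2(\Z_p)$, and let $T_0\subset H_0$ be the unramified nonsplit torus. We identify $(G_p,T_p)$ with $(H^n,T_0^n)$. The group $T_0\cong\Z/(p+1)\times\Z_p$ has a topological generator $\tau$, and it acts simply transitively on $\mathbb{P}^1(\Q_p)$. Let $\cO\subset\Qp$ be the ring of integers of a finite extension of $\Q_p$, with residue field $\FF$.

\subsection{Torus Invariants Modulo $p$}
Restrictions to tori were studied in detail by Morra \cite{Mor}. The bound that we need has a short direct proof.

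\begin{lemma}\label{lem:torus}
Let $\rho$ be an absolutely irreducible smooth representation of $H$ over $\FF$. Then $\dim\rho^{T_0}\leq2$, and $\dim\rho^{T_0}\leq1$ if $\rho$ is not supersingular.
\end{lemma}

\begin{proof}
Suppose that a smooth representation of $T_0$ is an increasing union of $\FF[\tau]$-modules, each generated by $d$ elements. These modules are finite-dimensional, so the kernel and cokernel of $\tau-1$ on each have the same dimension. Hence the invariants have dimension at most $d$. The hypothesis passes to subquotients, since $\FF[\tau]$ is a principal ideal domain.

A principal series restricts to the space of locally constant functions on $T_0$, which is an increasing union of cyclic modules. This settles the case where $\rho$ is not supersingular.

If $\rho$ is supersingular, it is a quotient of the cokernel of the Hecke operator $\mathcal{T}$ on $\text{c-Ind}_{H_0}^H\sigma$, where $\sigma$ is a twist of ${\rm Sym}^k\FF^2$ and $0\leq k\leq p-1$ \cite{BL}. The compact induction is a direct sum of spaces $\sigma_v$ indexed by the vertices of the tree. The operator $\mathcal{T}$ maps $\sigma_w$ into the sum of the $\sigma_v$ with $v$ adjacent to $w$. Its component $\sigma_w\to\sigma_v$ has as image the line $\sigma_{v,w}$ fixed by the pro-$p$ Iwahori subgroup of the edge. For a given $v$, these $p+1$ lines are spanned by the $k$-th powers of the $p+1$ linear forms over $\FF_p$, taken up to scalars. So any $p$ of them span $\sigma_v$.

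Let $S_j$ be the sum of the $\sigma_v$ at distance $j$ from the vertex fixed by $H_0$. It is spanned by the lines $\sigma_{v,w}$ with $v$ at distance $j$ and $w$ at distance $j+1$. The group $T_0$ permutes these lines transitively, so $S_j$ is cyclic over $\FF[\tau]$. Also the component $S_{j+1}\to S_j$ of $\mathcal{T}$ is surjective, so the image of $S_j$ in $\rho$ is contained in that of $S_{j+2}$. Thus $\rho$ is the increasing union of the images of $S_j+S_{j+1}$, and each of these has two generators.
\end{proof}

\subsection{Blocks}
We recall the results of Pa\v{s}k\={u}nas \cite{Pas}, which require $p\geq5$. The category of smooth representations of $H$ on torsion $\cO$-modules which are locally of finite length is the product of subcategories indexed by blocks. Let $\fB$ be a finite union of blocks, each containing an absolutely irreducible representation. Then $\fB$ is a finite set of absolutely irreducible representations.

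Let $\fC$ be the category of Pontryagin duals of the representations all of whose irreducible subquotients lie in $\fB$. It is stable under products, closed submodules and quotients. Let $P$ be the direct sum of the projective envelopes of the $\rho^\vee$ for $\rho\in\fB$. Put $E=\End(P)$, and let $Z$ be the centre of $E$.

\begin{enumerate}
\item[(P1)] The functor $\Hom(P,-)$ is an equivalence from $\fC$ to the category of compact right $E$-modules. The ring $Z$ acts functorially and continuously on the objects of $\fC$ \cite[Sections~1.1 and~5]{Pas}.
\item[(P2)] The ring $Z$ is the product, over the blocks in $\fB$, of pseudodeformation rings with fixed determinant \cite[Theorem~1.5]{Pas}. These are complete noetherian local $\cO$-algebras with residue field $\FF$, and they have dimension $3$ modulo $p$.
\item[(P3)] A supersingular block has one element, and its factor of $E$ equals its factor of $Z$. For the two types of block consisting of principal series, the factor of $E$ is free of rank $4$ over its centre. For a block containing a character, it is a $3\times3$ generalized matrix algebra, each of whose entries is generated over the centre by at most two elements. See \cite[Sections~6, 8, 9 and~10.5]{Pas}, and also \cite[Section~5]{JNW}.
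\end{enumerate}

\begin{lemma}\label{lem:N}
The $Z$-module $N=P/(\tau-1)P$ is generated by $18$ elements.
\end{lemma}

\begin{proof}
Let $\fz$ be a maximal ideal of $Z$. It is finitely generated, so $\Hom(P,P/\fz P)=E/\fz E$. By (P1) and (P3), the representation $(P/\fz P)^\vee$ is either irreducible and supersingular, or of length at most $18$ with no supersingular constituent. By Lemma~\ref{lem:torus}, its $T_0$-invariants have dimension at most $18$. Their dual is $N/\fz N$. Now apply Nakayama's lemma for compact modules over each local factor of $Z$.
\end{proof}

\subsection{Completed Homology}
Let $M=\cO[[X]]$ be the module of $\cO$-valued measures on $X$. It is finitely generated over the noetherian ring $\cO[[H_0^n]]$, and $C(X)$ is its space of continuous linear forms. Completed tensor products are taken over $\cO$.

\begin{lemma}\label{lem:surj}
For suitable $\cO$, $\fB$ and $a\geq1$, there is a continuous $G_p$-equivariant surjection $\theta:(P^{\hot n})^{\oplus a}\to M$.
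\end{lemma}

\begin{proof}
The dual $M^\vee$ is an admissible smooth representation of $H^n$. Fix one factor $H$. Taking invariants under compact open subgroups of the other factors shows that $M^\vee$ is a union of admissible representations of $H$. So it is locally of finite length \cite[Theorem~2.3.8]{Em2}.

Each isotypic component of the $H$-socle is stable under $H^n$. It therefore contains a nonzero vector which is fixed by a given open pro-$p$ subgroup of $H^n$ and killed by the maximal ideal of $\cO$. There are finitely many such vectors, and hence finitely many isotypic components. After enlarging $\cO$, the corresponding representations are absolutely irreducible. Thus we can choose $\fB$ so that $M$ lies in $\fC$ for each of the $n$ factors.

For a compact $H^n$-module $M'$ with this property, we have
$$\Hom_{H^n}(P^{\hot n},M')=\Hom_H\big(P,\dots\Hom_H(P,M')\dots\big),$$
where the factors are used one at a time and all maps are continuous (compare \cite[Appendix~B]{GN}). Each intermediate module is a closed submodule of a product of copies of $M'$, so it lies in $\fC$ for the remaining factors. By (P1), this functor of $M'$ is exact, and it vanishes only when $M'=0$.

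Let $M_0\subset M$ be the sum of the images of all maps $P^{\hot n}\to M$. As $M$ is noetherian, $M_0$ is the sum of finitely many of them, and in particular it is closed. By exactness $\Hom_{H^n}(P^{\hot n},M/M_0)=0$. Hence $M_0=M$.
\end{proof}

Put $R=Z^{\hot n}$. By (P2) and Noether normalization, $R$ is finite over $\Z_p[[x_1,\dots,x_{3n}]]$. By functoriality, $\theta$ commutes with each of the $n$ copies of $Z$. Its kernel is therefore an $R$-submodule. So $R$ acts on $M$, commuting with $G_p$ and with every continuous $G_p$-equivariant endomorphism.

Let $M_T$ be the module of $T_p$-coinvariants of $M$. Then $\theta$ induces a surjection $(N^{\hot n})^{\oplus a}\to M_T$, and Lemma~\ref{lem:N} gives the following.

\begin{proposition}\label{prop:finite}
The $R$-module $M_T$ is finitely generated.
\end{proposition}

\section{Interpolation of Eigenforms}\label{sec:interp}

We now prove Proposition~\ref{prop:interp}. The number of generators of $M_T$ depends on the level, so Proposition~\ref{prop:finite} alone would not bound the dimension of $\cA$ uniformly. We show that $\phi_\g$ can be recovered from its eigenvalues and $81n$ further parameters.

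\subsection{Eigenvalues}
Let $\TT\subset\End_R(M_T)$ be the $R$-algebra generated by the ${\rm T}_\fq$ and by the idempotents of the decomposition $X=\coprod X_\fm$. It is commutative and finite over $R$. The continuous linear forms on $M_T$ are the elements of $C(X)^{T_p}$.

The ring $R$ commutes with $G_p$, with the ${\rm T}_\fq$ and with these idempotents. So it preserves the line described in Lemma~\ref{lem:mult}. Hence $\phi_\g$ is an eigenvector for $\TT$, and we denote its character by $\omega_\g:\TT\to\Qp$. Like $\phi_\g$, this character is continuous with values in a finite extension of $\Q_p$.

\subsection{Local Parameters}
Fix generators $\nu_1,\dots,\nu_{18}$ of $N$ over $Z$, and fix $\g\in\cF$. Let $N_i^*$ be the space of linear forms $N\to\Qp$ on which $Z$ acts through the restriction of $\omega_\g$ to the $i$-th factor of $R$. Evaluation at the $\nu_j$ embeds $N_i^*$ in $\Qp^{18}$. Its elements may be viewed as continuous linear forms on $P$.

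The pullback $\phi_\g\circ\theta$ has $a$ components, each lying in $N_1^*\otimes\dots\otimes N_n^*$. Let $Y_i\subset N_i^*$ be the span of the linear forms obtained from these components by fixing all the variables except the $i$-th. Then every component lies in $Y_1\otimes\dots\otimes Y_n$.

\begin{lemma}\label{lem:line}
Let $\phi:M_T\to\Qp$ be an additive map such that
\begin{enumerate}
\item $\phi(b\mu)=\omega_\g(b)\phi(\mu)$ for all $b\in\TT$ and $\mu\in M_T$;
\item every component of $\phi\circ\theta$ lies in $Y_1\otimes\dots\otimes Y_n$.
\end{enumerate}
Then $\phi$ is a multiple of $\phi_\g$.
\end{lemma}

\begin{proof}
By (1) and Proposition~\ref{prop:finite}, $\phi$ is continuous with values in a finite extension of $\Q_p$. So it belongs to $C(X_\fm)^{T_p}$ and has the Hecke eigenvalues of $\g$.

Pulling back by a component of $\theta$ and fixing all variables but the $i$-th is equivariant for the $i$-th factor $H$. Since $\phi_\g$ is locally algebraic, $Y_i$ consists of locally algebraic linear forms on $P$. By (2), $\phi\circ\theta$ is then locally algebraic for $H^n$. Pullback by $\theta$ is injective and equivariant, so $\phi$ is locally algebraic. Now Lemma~\ref{lem:mult} applies.
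\end{proof}

\subsection{Proof of Proposition~\ref{prop:interp}}
Fix a finite presentation of the $\TT$-module $M_T$, with generators $\mu_1,\dots,\mu_e$. We write the conditions of Lemma~\ref{lem:line} as a linear system in the unknowns $\phi(\mu_1),\dots,\phi(\mu_e)$.

Condition (1) says that the unknowns satisfy the relations of the presentation, specialized by $\omega_\g$.

For condition (2), a subspace $Y_i\subset\Qp^{18}$ of dimension $d$ is the graph of a linear map from some $d$ of the coordinates to the others. Once these coordinates are chosen, it is cut out by linear equations with $d(18-d)\leq81$ free coefficients. We extend $\omega_\g$ to
$$\TT[z]=\TT[z_1,\dots,z_{81n}]$$
by sending the variables to these coefficients, and any unused variables to $0$. Each component of $\phi\circ\theta$ is determined by its values on the tensors $\nu_{j_1}\otimes\dots\otimes\nu_{j_n}$, whose images in $M_T$ are fixed $\TT$-linear combinations of the $\mu_j$. Condition (2) says that this array of values satisfies the equations of $Y_i$ in its $i$-th index, for every $i$.

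The matrix of the system is therefore $\omega_\g(D)$, where $D$ is a matrix over $\TT[z]$ which depends only on the chosen coordinates. By Lemma~\ref{lem:line}, $\omega_\g(D)$ has rank $e-1$. Choose $e-1$ rows of $D$ which stay independent under $\omega_\g$, and let $\delta_1,\dots,\delta_e\in\TT[z]$ be their signed maximal minors. By Cramer's rule there is $\kappa_\g\neq0$ with
$$\omega_\g(\delta_j)=\kappa_\g\phi_\g(\mu_j)\qquad(1\leq j\leq e).$$

As $\g$ varies, there are only finitely many possible choices of coordinates and rows. Let $\cA$ be the product of one copy of $\TT[z]$ for each choice that occurs, and define $\omega_\g$ on $\cA$ through the copy chosen for $\g$. The minors give elements $\delta_j\in\cA$ for which the last identity holds for all $\g\in\cF$.

Given $y\in G_f$, let $\mu\in M_T$ be the sum of the Dirac measures at the images of $y$ in the sets $X_\fm$. Then $\phi_\g(\mu)=\phi_\g(y)$ for all $\g$. Write $\mu=\sum b_j\mu_j$ with $b_j\in\TT$, and take $a_y=\sum b_j\delta_j$. \qed

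\section{Separation of Two Forms}\label{sec:sep}

\subsection{Linear Relations between Periods}

\begin{lemma}\label{lem:linear}
Let $\g,\g'\in\cF$, let $s\in T_f$, and let $\beta$ be an algebraic number. Suppose that $\g\neq\g'$ or $\beta=0$. Then only finitely many $\chi\in\bigcup_m\Xi_m$ satisfy
\begin{equation}\label{eqn:linear}
I_\chi(\g)=\beta\chi(s)I_\chi(\g').
\end{equation}
\end{lemma}

\begin{proof}
Suppose that there are infinitely many. If $\beta=0$, all terms involving $\g'$ below are to be omitted.

\emph{Step 1: Galois averaging.} The functions
$$F_m(t)=\phi_\g(t\xi_m)-\beta\phi_{\g'}(ts^{-1}\xi_m)$$
on $Cl_m$ take values in a number field $E_0$ independent of $m$, and (\ref{eqn:linear}) says that $\sum_t\chi(t)F_m(t)=0$. Choose $b\geq1$ such that ${\rm Gal}(E_0(\mu_{\ell^\infty})/E_0)$ contains $1+\ell^b\Z_\ell$. The same relation then holds with $\chi^{1+\ell^bj}$ in place of $\chi$, for every integer $j$. By Fourier inversion on the cyclic group $Cl_m/\ker\chi^{\ell^b}$, we get
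\begin{equation}\label{eqn:average}
\sum_{h\in\ker\chi^{\ell^b}}\chi(h)F_m(th)=0\qquad(t\in Cl_m).
\end{equation}

We may assume $m\geq2b$. Then
$$\ker\chi^{\ell^b}=\Delta\times(1+\ell^{m-b}\Z_\ell)/(1+\ell^m\Z_\ell),$$
and $\psi(x)=\chi_\fl(1+\ell^{m-b}x)$ is a primitive additive character modulo $\ell^b$. Passing to an infinite subset of the $\chi$, we may assume that $\psi$ is fixed. Consider the operator
$$\Theta=\sum_{x=0}^{\ell^b-1}\psi(x)\,u(x\ell^{-b}).$$
In the Kirillov model at $\fl$, for an additive character $\psi_0$ of conductor $\Z_\ell$, it multiplies $W(y)$ by $\sum_x\psi(x)\psi_0(xy\ell^{-b})$. This sum equals $\ell^b$ for some unit $y$. Hence $\Theta\Phi_\fl\neq0$.

Fix representatives for $\Delta$ in $T_f$. By (\ref{eqn:commute}), the relation (\ref{eqn:average}) becomes
\begin{equation}\label{eqn:delta}
\sum_{\delta\in\Delta}\Big((\Theta\phi_\g)(t\delta\xi_m)-\beta\,(\Theta\phi_{\g'})(t\delta s^{-1}\xi_m)\Big)=0.
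\end{equation}
It holds for all $t\in T_f$ and infinitely many $m$.

\emph{Step 2: Grouping the terms.} Let $W_\g\subset C(G(F)\backslash G_f)$ be the span of the translates of $\phi_\g$ under $G_f^p$. It is an irreducible representation, isomorphic to $\pi_f^p$, and $T_p$ acts trivially on it. Let $r_1=1,r_2,\dots,r_k$ represent the distinct classes of the elements $\delta$ and $\delta s^{-1}$ modulo $T(F)T_f^\fl$. For $\gamma\in T(F)$, $y\in T_f^\fl$ and any function $\varphi$ on $G(F)\backslash G_f$, we have
$$\varphi(t\gamma r_iy\xi_m)=(y\varphi)(tr_i\xi_m).$$
So (\ref{eqn:delta}) takes the form
\begin{equation}\label{eqn:grouped}
\sum_{i=1}^k\varphi_i(tr_i\xi_m)=0,
\end{equation}
with $\varphi_i\in W_\g+W_{\g'}$ independent of $m$.

Here $\varphi_1=\varphi+\varphi'$, where $\varphi'\in W_{\g'}$ and $\varphi=\sum_yy\Theta\phi_\g\in W_\g$ is a nonempty finite sum of translates by elements $y\in T_f^\fl$. We claim that $\varphi\neq0$. Normalize the $T_v$-invariant linear forms of Lemma~\ref{lem:wald} to take the value $1$ at $\Phi_v$, and apply their tensor product over $v\nmid p\fl$. This sends $\varphi$ to a positive integer multiple of $\Theta\Phi_\fl$, which proves the claim.

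\emph{Step 3: Distribution.} The $\varphi_i$ are uniformly continuous. By Proposition~\ref{prop:CV} and (\ref{eqn:grouped}),
$$\sum_{i=1}^k\varphi_i(t_0r_ib_i)=0\qquad(t_0\in T_f,\ b_1,\dots,b_k\in G_f^1).$$
Varying $b_1$ alone, we see that $\varphi_1$ is right invariant under $G_f^1$ on the set $G(F)T_fG_f^1$.

Let $\varepsilon$ be the character of $G_f$ obtained by composing the reduced norm with $\eta$. The kernel of $\eta$ on the finite id\`eles is generated by the norms from $K$ and the totally positive elements of $F$, and the latter are the reduced norms from $B^\times$. Hence $G(F)T_fG_f^1=\ker\varepsilon$. It follows that
$$(1+\varepsilon)\varphi_1=\varphi+\varphi'+\varepsilon\varphi+\varepsilon\varphi'$$
is invariant under $G_f^1$. This function lies in the sum of the irreducible representations $W_\g$, $W_{\g'}$, $\varepsilon W_\g$ and $\varepsilon W_{\g'}$. None of them has a nonzero vector fixed by $\SL_2(F_\fl)$, so the function is zero.

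By strong multiplicity one, $W_\g$ is not isomorphic to $W_{\g'}$. Nor is it isomorphic to $\varepsilon W_\g$ or $\varepsilon W_{\g'}$, since at a prime which ramifies in $K$ these two are ramified while $W_\g$ is not. Therefore $\varphi=0$, contradicting Step~2.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:sep}}
Lemma~\ref{lem:linear} with $\beta=0$ shows that, for each form in $\cF$, the period $I_\chi$ is nonzero for all but finitely many $\chi$. With Lemma~\ref{lem:wald}, this settles the case $c=0$.

Now let $\g\neq\g'$, and suppose that the equality in the proposition holds for infinitely many $\chi$. By Lemmas~\ref{lem:wald} and~\ref{lem:fe}, there is a constant $c_1$ such that these $\chi$ satisfy
$$I_\chi(\g)^2=c_1\,\chi(s_{\g'}s_\g^{-1})\,I_\chi(\g')^2.$$
The periods are algebraic and almost always nonzero, so $c_1$ is algebraic. Since $\ell$ is odd, there is $s\in T_f$ such that $s^2$ and $s_{\g'}s_\g^{-1}$ have the same image in $\Gamma\cong\Z_\ell$. Thus
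$$I_\chi(\g)=\pm\sqrt{c_1}\,\chi(s)I_\chi(\g').$$
One of the two signs occurs infinitely often, contrary to Lemma~\ref{lem:linear}. \qed

\end{document}
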